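# Yau's conjecture and Song's zero–infinity dichotomy in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song proved that a complete manifold of dimension between 3 and 7 which is thick at infinity contains either no saddle point minimal hypersurface or infinitely many. We remove the upper bound on the dimension. In particular, every closed Riemannian manifold of dimension at least 3, with an arbitrary smooth metric, contains infinitely many minimal hypersurfaces with singular set of codimension at least 7.

## 1. Introduction

Let $(M^{n+1},g)$, $n\ge2$, be connected, complete and without boundary. A *minimal hypersurface* is the support $S$ of a stationary integral $n$-varifold which is smooth and embedded outside a closed set of Hausdorff dimension at most $n-7$ (empty if $n\le6$). Its area is $|S|$. It is *closed* if it is compact and connected.

We call $M$ *thick at infinity* if every connected minimal hypersurface of finite area is compact. Closed manifolds and manifolds of bounded geometry are examples. For $n\le6$ this condition follows from the one in [S2].

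### Previous results

For closed manifolds with $n\le6$, infinitely many minimal hypersurfaces were found by Marques–Neves [MN] under the Frankel property, by Irie–Marques–Neves [IMN] for generic metrics, and by Song [S1] for all metrics. In the same dimensions, Montezuma [Mo] found one minimal hypersurface meeting a given mean concave domain. Song [S2], building on Gromov [Gr], proved the dichotomy quoted in the abstract.

For $n\ge7$, Y. Li [L] found infinitely many minimal hypersurfaces in closed manifolds with *generic* metrics. X. Li and T. Wang [LW] treat metrics invariant under a compact group whose orbits have codimension between 3 and 7. They point out that singularities obstruct Song's cylindrical construction for $n\ge7$. To my knowledge, the case of arbitrary metrics has remained open for $n\geq 7$, even for closed manifolds.

### New results

A *side* $\sigma$ of a closed minimal hypersurface $S$ is a component of the unit normal bundle of its regular part. There are either two sides of area $|\sigma|=|S|$, or one of area $2|S|$. Each side has small one-sided neighbourhoods $U_\sigma\subset M\setminus S$ (see §2). Write $P$ for perimeter and $\operatorname{tr}\chi_K$ for the boundary trace. For $K\subset U_\sigma$, the area of $\sigma$ pushed across $K$ is
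$$J_\sigma(K)=P(K;M\setminus S)+\int_\sigma(1-\operatorname{tr}\chi_K).$$
The side $\sigma$ is:

- *contracting* if, for some $U_\sigma$, every $K\subset U_\sigma$ of positive volume has $J_\sigma(K)>|\sigma|$;
- *expanding* if every $U_\sigma$ contains some $K$ with $J_\sigma(K)<|\sigma|$;
- *neutral* otherwise.

A *saddle* is a closed minimal hypersurface with no contracting side. A *trapping domain* is a nonempty compact smooth domain whose boundary has mean curvature vector pointing strictly outwards. The boundary may be empty, so a closed manifold is a trapping domain.

**Theorem A.** *Let $n\ge2$ and let $M$ be thick at infinity. Every trapping domain meets infinitely many saddles.*

**Corollary B.** *Every closed Riemannian manifold of dimension at least 3 contains infinitely many closed minimal hypersurfaces, and indeed infinitely many saddles.*

**Theorem C.** *Let $n\ge2$ and let $M$ be thick at infinity. Then $M$ contains either infinitely many saddles or none. If it contains none, then:*

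1. *there is no trapping domain, and every closed minimal hypersurface is stable;*
2. *for each compact domain $B$ there are nested bounded sets $(A_v)_{0\le v\le v_0}$ of finite perimeter, with $\operatorname{Vol}A_v=v$ and $A_{v_0}\supset B$, that are weakly mean convex in $B$ in the sense that $P(A_v)\le P(A_v\cup F)$ for all $F\subset B$.*

For $n\le6$, a saddle point in Song's sense is a saddle. Conversely, by the classification in [S2, Appendix A], a saddle is a saddle point in his sense or a limit of infinitely many of them. So Theorem C contains his zero–infinity alternative. Part 2 is a variational version of his weakly mean convex foliation. We do not claim its level set flow regularity, nor identify his residual minimizer $\Sigma_B$.

From [S1, S2] we take the strategy of finding a core, attaching cylinders, and comparing the widths with a finite set of areas. We attach the cylinders to smooth, strictly mean concave domains exhausting the core, never to its singular boundary. We then show that the min-max hypersurfaces stay in a fixed compact set. This also makes Song's width inequality *strict*, so his area comparison and parity statement are not needed. His deformation theorems are replaced by an order-preserving flow (§5).

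## 2. Singular minimal hypersurfaces

The index of a minimal hypersurface is that of its regular part. *Stable* means that the stability inequality holds for compactly supported functions on its sides. A closed minimal hypersurface with a contracting or neutral side is stable. Metrics converge smoothly unless stated otherwise.

Besides standard geometric measure theory, we use the following results, all of which are local.

**(F1)** [Wi, Theorem 19.1], [I]. If the supports of two stationary integral $n$-varifolds meet in an $\mathcal H^{n-1}$-null set, they are disjoint. Hence a connected minimal hypersurface has connected regular part. Also, two connected minimal hypersurfaces that cross at no common regular point are equal or disjoint.

**(F2)** [Wi, Theorem 18.1]. Suppose a stationary integral varifold has stable regular part, and its support is nowhere a union of three or more $C^{1,\alpha}$ sheets meeting along a common boundary. Then its support is a minimal hypersurface.

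**(F3)** [SS, Sh, D]. Let $V_j$ be stationary integral varifolds of bounded mass for metrics $g_j\to g$, supported on minimal hypersurfaces of index at most $p$. A subsequence converges to a varifold of the same kind, and the supports converge locally in Hausdorff distance. Away from at most $p$ points, the convergence over the regular part of the limit is smooth, with multiplicity.

**(F4)** [Wh, Theorem 4]. A varifold in a manifold with boundary *minimizes to first order* if $\delta V(Y)\ge0$ for compactly supported fields $Y$ pointing weakly inwards. Suppose the boundary is connected and mean convex, and the support of such a $V$ meets it. Then the boundary is minimal. If $V$ is also stationary and integral, it is a multiple of the boundary plus a varifold whose support misses the boundary.

**(F5)** For smooth $h$, a local minimizer of $P(A)+\int_Ah$ satisfies uniform density estimates, also in the presence of a smooth obstacle. Away from obstacles, its boundary is smooth off a set of dimension at most $n-7$, and is smooth wherever a ball touches it. Its mean curvature vector is $h$ times the outer normal.

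If $U$ is a smooth domain and $Y$ extends its outer normal with $|Y|\le1$, then
$$P(A\cap U)\le P(A)-\int_{A\setminus U}\operatorname{div}Y,\qquad P(A\cup U)\le P(A)+\int_{U\setminus A}\operatorname{div}Y.$$
Thus taking $h$ *large outside* a compact $U$ confines minimizers to $U$. Likewise, a minimizer among sets containing a trapping domain $D$ contains a neighbourhood of $D$, provided $h<|\vec H|$ on $\partial D$.

We record a consequence of (F1) and (F3).

**(C)** If $M$ is thick at infinity, connected stable $g_j$-minimal hypersurfaces $S_j$ of bounded area that meet a fixed compact set subconverge in Hausdorff distance to a stable closed one. Indeed, components of the limit are compact and isolated, and $S_j$ is connected. If the $S_j$ miss a closed minimal hypersurface $S'$, or miss hypersurfaces $S_j'\to S'$ of the same kind, the limit equals $S'$ or misses it.

A closed minimal hypersurface $S$ is a cycle mod 2. In the double cover of $M$ dual to it, the preimage of $S$ bounds an open set $E$ that projects isometrically onto $M\setminus S$. The regular part of $\partial E$ is the unit normal bundle of the regular part of $S$. By (F1), the sides have disjoint closures in $\partial E$. We define $U_\sigma$ as the part in $E$ of a small neighbourhood of $\bar\sigma$.

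A *collar* of $\sigma$ is an open set $K$ that lies in a one-sided neighbourhood and contains a smaller one. Its *front* is $\partial K\setminus S$.

**Lemma 1.** *Let $Z$ be a closed set of dimension at most $n-7$. A varifold $V$ of locally finite mass, with $\|V\|(Z)=0$ and stationary off $Z$, is stationary.*

*Proof.* We use Riesz potentials, as in the removability theorems of Harvey–Lawson. Work in a small ball with a cutoff $\zeta$, and let $s=n-3$. The function $d(x_i,\cdot)^{-s}$ has Hessian of nonpositive trace on every hyperplane $\Pi$.

Cover $Z\cap\operatorname{spt}\zeta$ by finitely many balls $B(x_i,r_i)$, with $x_i\in Z$ and $\sum r_i^s<\delta$. Put $\psi=\sum r_i^s\,d(x_i,\cdot)^{-s}$ and $\eta=(1-\psi)_+$. Testing with $\zeta^2\eta^2\nabla\psi$ gives
$$\int\zeta^2\eta|\nabla^\Pi\psi|^2\,dV\le\int|\nabla\zeta|^2\,dV.$$
So $\zeta\nabla^\Pi(\eta^2)$ is bounded in $L^2(V)$. As $\delta\to0$, we have $\eta\to1$ locally smoothly off $Z$, so $\zeta\nabla^\Pi(\eta^2)\to0$ in $L^1(V)$. Hence $\delta V(Y)=\lim\delta V(\eta^2Y)=0$ for $Y$ supported in $\{\zeta=1\}$. ∎

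Let $G$ be an open set whose boundary is a locally finite disjoint union of closed minimal hypersurfaces. A *half-ball* of $G$ is a half, lying in $G$, of a small ball about a regular point of $\partial G$, together with its face on $\partial G$.

In Lemmas 2 and 3 we also allow a component of $\partial G$ to be minimal only for a metric equal to $g$ near its singular set, provided its $g$-mean curvature vector points weakly into $G$. This extension is used only in Lemma 13.

**Lemma 2.** *Let $V$ be an integral varifold of finite mass in $G$, stationary in the part of $G$ near $\partial G$. Suppose that in each half-ball $V$ is the interior part of an integral varifold $V^+$ that minimizes to first order. Then $\operatorname{spt}V$ does not accumulate at $\partial G$.*

*Proof.* If the face of a half-ball is not minimal, $V^+$ misses it by (F4). Otherwise let $y$ be the distance to the face. Then $\delta V^+(Y)=\int Y\cdot\nabla y\,d\lambda$ for a measure $\lambda\ge0$ on the face. Test with $\phi\,\eta(y/s)\nabla y$, where $\phi\ge0$ and $\eta$ decreases from 1 to 0. Letting $s\to0$ gives
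$$\int\phi\,d\lambda\le\int_{\{y=0\}}\operatorname{div}_\Pi(\phi\nabla y)\,dV^+=0.$$
So $V^+$ is stationary, and by (F4) the support of $V$ does not accumulate at the face.

By Lemma 1, $V$ is stationary in a full neighbourhood of $\partial G$ in $M$. Its support there meets $\partial G$ only in singular points. By (F1) it misses $\partial G$. ∎

Given $b(\sigma)\in\{0,1\}$ for each side $\sigma$ facing $G$, put
$$J_b(K)=P(K;G)+\sum_\sigma\int_\sigma|\operatorname{tr}\chi_K-b(\sigma)|,\qquad K\subset G.$$
In a half-ball this is the perimeter of $K$ or of $G\setminus K$, with the face included. So $J_b$ is lower semicontinuous in $L^1_{\rm loc}$, and inward flows produce competitors. Lemma 2 therefore gives:

**Lemma 3.** *If $K$ locally minimizes $J_b$ near $\partial G$ and $J_b(K)<\infty$, then $\partial K\cap G$ does not accumulate at $\partial G$. In particular $\operatorname{tr}\chi_K$ is constant on each side.*

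The next lemma says that stable sheets cannot be joined by small necks near the singular set. Its proof uses the Schoen–Yau combination of stability with the Bochner formula. See [Wa, §3] for a related result.

**Lemma 4.** *Let stable closed $g_j$-minimal hypersurfaces $S_j$ of bounded area converge to $S$, with $g_j\to g$.*

*(a) Each side $\sigma_j$ of $S_j$ converges to a single copy of a side $\sigma$ of $S$. In particular $|\sigma_j|\to|\sigma|$.*

*(b) If $S_j\cap S=\emptyset$, then for large $j$, $S_j$ is a single sheet over a side of $S$ and is the front of a collar. These collars shrink to $S$.*

*Proof.* (a) Over compact parts of a side of $S$, the sheets are ordered by signed height. So $\sigma_j$ converges to $m$ disjoint copies of sides of $S$. Suppose $m\ge2$.

The singular sets have zero capacity. The Michael–Simon inequality gives a uniform embedding $H^1(\sigma_j)\subset L^q$ for some $q>2$. Hence $H^1(\sigma_j)\subset L^2$ is compact. Let $f_j$ be an eigenfunction for the first positive eigenvalue $\lambda_j$, with $\|\nabla f_j\|_2=1$. Cutoffs supported on two different copies show that $\lambda_j\to0$.

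Let $w=|\nabla f_j|$. Since $\operatorname{Ric}_{\sigma_j}\ge-C-\frac{n-1}n|A|^2$, the Bochner formula gives $w\Delta w\ge-(C+\frac{n-1}n|A|^2)w^2$. Combined with stability, this yields, for compactly supported $\eta$,
$$\frac1n\int|\nabla(\eta w)|^2\le\int w^2|\nabla\eta|^2+C\int\eta^2w^2 .$$
Moser iteration shows that $f_j$ is bounded, so Caccioppoli's inequality gives $\int_{B_r}w^2\le C_jr^{n-2}$. The singular set is $\mathcal H^{n-4}$-null. We may therefore let $\eta\to1$ with $\int w^2|\nabla\eta|^2\to0$. Thus $\|\nabla f_j\|_q\le C$ uniformly in $j$.

Now $\|\Delta f_j\|_2=\sqrt{\lambda_j}\to0$. On each copy, after subtracting constants, $f_j$ subconverges in $H^1_{\rm loc}$ to a harmonic function of finite energy. This function is constant, by zero capacity. The part of $\sigma_j$ near the singular set of $S$ has small area, and hence small energy by the $L^q$ bound. So $\|\nabla f_j\|_2\to0$, a contradiction.

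(b) Being connected, $S_j$ lies in one $U_\sigma$. If it has $m$ sheets over $\sigma$, its unit normal bundle has $2m$. By (a), $m=1$. So $S_j\to\bar\sigma$ as flat chains mod 2 in the double cover, and the two bound a set of small volume. This set is a union of components of the complement of $S_j\cup\bar\sigma$. It is the required collar. ∎

When $M$ is thick at infinity, (C) and Lemma 4(b) give:

**(∗)** A contracting side $\sigma$ of $S$ has a connected one-sided neighbourhood meeting no stable closed minimal hypersurface that is disjoint from $S$ and has area at most $|\sigma|$.

## 3. The region generated by a trapping domain

We follow Gromov's use of $\mu$-bubbles and $n$-convex functions [Gr]. Call $u$ *strictly $n$-concave* if it is locally semiconcave and, locally, $\operatorname{tr}_\Pi\nabla^2u\le-c<0$ almost everywhere, for all hyperplanes $\Pi$. A minimum of two such functions is again one. If $u$ is smooth, its regular sublevel sets have mean curvature vector pointing strictly outwards. We need three further properties.

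**(P1)** A smooth such $u$ has no local minimum on the support of a stationary varifold. To see this, make the minimum strict by a small quadratic term, and test with $\chi(u)\nabla u$ for a nonincreasing cutoff $\chi$.

**(P2)** On compact subsets, the Greene–Wu convolutions $u_r(x)=\int u(\exp_x\xi)\phi_r(\xi)\,d\xi$ are smooth and strictly $n$-concave for small $r$. They converge to $u$ uniformly, in $W^{1,1}$, and smoothly where $u$ is smooth.

Indeed, $u_r$ is locally an average of functions $u\circ\Phi$ with $\Phi$ close to the identity in $C^2$. Writing $\nabla^2u=Cg-Q$ with $Q\ge0$ shows that each $u\circ\Phi$ satisfies the inequality with $c/2$. The singular part of its Hessian is nonpositive, so averaging preserves the inequality.

**(P3)** Let $\partial A$ be compact, as regular as in (F5), and with outward mean curvature at least $c>0$. Let $d=d(A,\cdot)$. Suppose $\operatorname{Ric}\ge-\kappa$ on $\{0<d<\delta\}$, with $0\leq\kappa\delta<c$. Then for each $a>0$ and all large $\lambda$, the function $-e^{-\lambda d}$ is strictly $n$-concave on $\{a<d<\delta\}$.

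Indeed, nearest points on $\partial A$ are regular. Riccati comparison gives $\Delta d\le-c'<0$ and $\nabla^2d\le C_ag$. With $\vartheta=|\nabla^\Pi d|$, it follows that
$$\operatorname{tr}_\Pi\nabla^2d-\lambda\vartheta^2\le-(1-\vartheta^2)c'+\big((n-1)C_a-\lambda\big)\vartheta^2\le-c'.$$
The equidistant hypersurfaces have area at most $|\partial A|$.

**Lemma 5.** *Let $O$ be a bounded smooth open set, and let $T=\partial A\cap\bar O$ lie in $O$. Suppose $h\ge0$ and $A$ minimizes $P+\int h$ among sets agreeing with it outside $O$, strictly among its subsets. Then $A$ can be changed in a compact subset of $O$ so that its boundary in $O$ is smooth, has area at most $|T|+1$, and has mean curvature vector pointing strictly outwards.*

*Proof.* Let $A_\eta$ minimize $P+\int(h+\eta)$ in the same class. Submodularity of perimeter gives $A_\eta\subset A$. Hence $A_\eta\to A$ as $\eta\downarrow0$, and the perimeters converge. By the density estimates, $\partial A_\eta$ misses $\partial O$ for small $\eta$. Apply (P3) and (P2) to its part in $O$, and choose a regular level set by the coarea formula. ∎

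**Lemma 6.** *(a) A contracting side has arbitrarily thin collars whose smooth front has mean curvature vector pointing strictly into the collar.*

*(b) An expanding side $\sigma$ has arbitrarily thin collars whose smooth front has area at most $|\sigma|+1$ and mean curvature vector pointing strictly out of the collar.*

*Proof.* (a) Let $\eta>0$ be small. A small normal bump changes volume to first order and area to second order. So there is a smooth $0\le h\le\eta$, compactly supported in $U_\sigma$, with
$$\inf_{K\subset U_\sigma}\Big(J_\sigma(K)-\int_Kh\Big)<|\sigma|.$$
Take a minimizer $K$ of largest volume. As $\eta\to0$ it converges to $\emptyset$, because $\sigma$ is contracting. By the density estimates it avoids the outer boundary of $U_\sigma$. Its trace is constant by Lemma 3. The trace is not 0, since $P(K)\ge\eta\operatorname{Vol}K$. So $K$ is a collar. Apply Lemma 5 to its complement near the front.

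(b) Minimize $J_\sigma(K)+\int_Kh$, where $h\ge0$ vanishes near $S$ and is large outside a thin neighbourhood of $S$. The minimum is less than $|\sigma|$. By Lemma 3, a minimizer of least volume is a collar. Apply Lemma 5 near its front. ∎

Part (b) also holds in the extended setting of Lemma 3. The next proposition does not require thickness at infinity.

**Proposition 7.** *Let $D$ be a connected trapping domain. There are a connected open set $X=X(D)\supset D$, a smooth strictly $n$-concave Morse function $u$ on $X\setminus\operatorname{int}D$, and an exhaustion of $X$ by trapping domains $D_k=D\cup\{u\le t_k\}$, with $D_0=D$, such that:*

1. *Every connected minimal hypersurface of $M$ that meets $X$ meets $D$.*
2. *$\partial X$ is a stable minimal hypersurface, possibly empty, of area at most $|\partial D|$.*
3. *In each half-ball of $X$, the outer normals of $\partial D_k$ converge locally uniformly to the outer normal of the face.*
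4. *Each component $Q$ of $X\setminus\operatorname{int}D_k$ contains exactly one component $T$ of $\partial D_k$, and $|Q\cap\{u=t\}|<|T|$ for $t>t_k$.*

*Proof.* Near $\partial D$ take $u=-e^{-\lambda d}$, with $d$ the signed distance. Let $B_k$ be a compact exhaustion of $M$. Suppose $D_k$ is constructed and $u$ is defined slightly beyond it.

*Step 1: a finite sequence of minimizers.* Choose $0<c<1/(k+1)$ smaller than $|\vec H|$ on $\partial D_k$. Choose $h\ge c$, equal to $c$ near $B_k\cup D_k$ and large outside a compact domain $B'$. Choose $\delta<1/(k+1)$ as in (P3), using a Ricci bound on the unit neighbourhood of $B'$.

Set $A^0=D_k$ and $d_j=d(A^j,\cdot)$. Take $h_j\ge h$, equal to $h$ on $\{d_j\le\delta/4\}$ and large outside a smooth domain contained in $\{d_j<\delta/3\}$. Let $A^{j+1}$ minimize $P+\int h_j$ among sets containing $D_k$. By (F5) the obstacle is not touched, and $A^{j+1}\subset B'\cap\{d_j<\delta/3\}$. Since $h_j\le h_{j-1}$ on $A^j$, submodularity allows us to take $A^{j+1}\supset A^j$.

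As $B'$ is compact, $A^m\subset\{d_{m-1}<\delta/4\}$ for some $m$. Put $A_k=A^m$. In $B_k$ its boundary is stable and has constant mean curvature $c$. Also $P(A_k)\le P(A')$ whenever $D_k\subset A'\subset A_k$.

*Step 2: extending $u$.* We glue as in Richberg's method. Choose $\delta/2<b_0<\dots<b_m<\delta$ and put $O_j=\{d_j<b_j\}$. Let $O_{-1}$ be a thin open sublevel neighbourhood of $D_k$. Then $A^j\subset O_{j-1}\Subset O_j$.

Suppose $u$ is defined on $O_{j-1}\setminus\operatorname{int}D$, is less than $t$, and tends to $t$ at $\partial O_{j-1}$. Choose $a,\eta>0$ such that $\{d_j\le2a\}\subset O_{j-1}$ and $u<t-2\eta$ there. Let $w=t-\eta-\eta e^{-\lambda d_j}$, with $\lambda$ from (P3). Replace $u$ by $\min(u,w)$ on $O_{j-1}$ and by $w$ on $O_j\setminus O_{j-1}$. We have $w>u$ on $\{d_j\le2a\}$ and $w<u$ near $\partial O_{j-1}$. So the new function is strictly $n$-concave and satisfies the hypothesis for $O_j$.

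At the end, $u$ is an increasing function of $d_m$ near $\partial O_m$. Smooth it by (P2) and make it Morse, leaving it unchanged near $D_k$. Let $D_{k+1}$ be a regular sublevel set with boundary near $\partial O_m$.

Take the smoothing parameter so small that, at each $x\in\partial D_{k+1}$, the vector $\nabla u(x)$ is a positive combination of vectors within $1/(k+1)$ of gradients $\nabla d_m(x')$. Here $x'$ ranges over a small ball about $x$ contained in $O_m$. By (P1) and (P2), a stationary varifold missing $D$ also misses $O_m$.

*Step 3: parts 1 and 4.* Put $X=\bigcup D_k$. Part 1 follows from (P1). The Hessian of $u$ has at least two negative eigenvalues. So components of $\{t_k\le u\le t\}$ are neither created nor merged as $t$ increases. Moreover $\operatorname{div}(\nabla u/|\nabla u|)<0$. These facts give part 4 and the connectedness of $X$.

The divergence inequality also gives $P(D_k)\le P(A'\cap D_k)$ for $A'\supset D$. By submodularity,
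$$P(A_k)\le P(A'\cup D_k)\le P(A')\qquad\text{whenever }D\subset A'\subset A_k.\tag{1}$$

*Step 4: parts 2 and 3.* By (1), Allard's compactness theorem and monotonicity, $\partial A_k$ subconverges to a stationary integral varifold with support $\partial X$ and mass at most $|\partial D|$.

In a half-ball of $X$, apply (1) after removing from $A_k$ a thin cylinder over the face. This shows that the part of $\partial A_k$ in the half-ball converges with multiplicity one. By Allard's regularity theorem and Schauder estimates it converges smoothly. Hence the regular part of $\partial X$ is stable.

Suppose three or more sheets of $\partial X$ met along an edge. Their conormals are distinct by Hopf's lemma and balanced by stationarity. So all the wedges between them have angle less than $\pi$. One of these wedges lies in $X$. By (1), its perimeter cannot be lowered by removing a set. But cutting off its corner lowers the perimeter, a contradiction. Part 2 now follows from (F2).

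At every stage $O_m$ misses $\partial X$. So in a half-ball, the geodesics that define the gradients $\nabla d_m(x')$ in Step 2 start on the single sheet of $\partial A_k$ in that half-ball. Their lengths tend to zero. This gives part 3. ∎

**From now on $M$ is thick at infinity.** The components of $\partial X$ are then closed. By part 1, $X(D')\subset X(D)$ whenever $D'\subset X(D)$. By part 1 and (C), the stable closed minimal hypersurfaces in $X$ with a given area bound lie in a compact subset of $X$.

**Lemma 8 (cutting).** *Let $Z$ be a finite disjoint union of closed minimal hypersurfaces. Let $G$ be a bounded component of $M\setminus Z$, or a component of $X\setminus Z$ where $Z\subset X=X(D)$. Suppose that, among the sides of $Z$ facing $G$, some side $\sigma$ of largest area is contracting. Then $G$ contains a trapping domain.*

*In the second case, the domain can be taken in any $D_k$ whose interior contains $Z$ and all stable closed minimal hypersurfaces in $X$ of area at most $|\sigma|$.*

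*Proof.* We use induction on the number of non-contracting sides of $Z$ facing $G$. If there are none, remove thin collars given by Lemma 6(a) from $G$, or from $G\cap D_k$.

Otherwise let $\sigma'$ be such a side. Minimize $J_b$, with $b=1$ on $\sigma'$ and $b=0$ on all other sides facing $G$. The minimum is at most $J_b(\emptyset)=|\sigma'|\le|\sigma|$. For each minimizer $K$, Lemma 3 and thickness show that $\partial K\cap G$ consists of stable closed minimal hypersurfaces of area at most $|\sigma|$. There are finitely many, since $G$ is bounded or they all meet $D$.

Some minimizer has trace 0 on $\sigma$. Indeed, if one has trace 1, the minimum is at least $|\sigma|$, and then $\emptyset$ is a minimizer. By (∗), the minimizers with trace 0 on $\sigma$ are those missing a fixed $U_\sigma$. They form a compact family. Choose one, $K$, that is maximal under inclusion.

Let $G'$ be the component of $G\setminus\bar K$ faced by $\sigma$. By maximality, every side of $\partial K\cap G$ facing $G'$ is contracting. For the same reason $\sigma'$ cannot face $G'$. Apply the induction hypothesis to $G'$ and $Z\cup(\partial K\cap G)$. ∎

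**Lemma 9.** *Every one-sided neighbourhood of a neutral side $\sigma$ of $S$ contains a saddle or a trapping domain.*

*Proof.* There are minimizers $K_j$ of $J_\sigma$, of positive volume, shrinking to $S$. By Lemmas 3 and 4 they are collars with connected minimal fronts $T_j$ of area $|\sigma|$. Take two of them with $\bar K_2\subset K_1\cup S$. If $T_2$ is not a saddle, it has a contracting side. This side faces a component of $K_1\setminus T_2$, all of whose sides have area $|\sigma|$. Apply Lemma 8. ∎

## 4. Widths and confinement

Let $W(s)=(1-s^2)^2/4$ on $[-2,2]$, extended evenly and convexly with bounded second derivative. On a compact manifold $N$, possibly with boundary, put
$$e_\varepsilon(v)=\tfrac\varepsilon2|\nabla v|^2+\tfrac1\varepsilon W(v),\qquad E_\varepsilon(v)=\frac1{c_0}\int_Ne_\varepsilon(v),\qquad c_0=\int_{-1}^1\sqrt{2W}.$$
Define
$$\ell_p(N)=\liminf_{\varepsilon\to0}\ \inf_{\mathcal A}\ \max_{\mathcal A}E_\varepsilon ,$$
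where $\mathcal A$ ranges over compact symmetric subsets of $H^1(N)\setminus\{0\}$ of $\mathbb Z_2$-cohomological index at least $p+1$ (the index of $S^p$). These widths are monotone under inclusion and continuous under bi-Lipschitz changes of metric.

A *$(p,\Lambda)$-interface* is a measure of mass at most $\Lambda$ that is a limit, as $\varepsilon\to0$, of energy measures of critical points of index at most $p$. Such critical points satisfy the Neumann condition. We use two known facts.

**(F6)** $\ell_p(N)$ is the mass of a $(p,\ell_p(N))$-interface [GG, Theorem 3]. The proof is an application of the abstract theory of [Gh] and is the same for the Neumann problem.

**(F7)** In $\operatorname{int}N$, an interface is the weight of a stationary integral varifold supported on a minimal hypersurface of index at most $p$ [HT, TW, Gu, H, Ga]. Off its support, the solutions converge locally uniformly to $\pm1$. Wherever they converge uniformly to $\pm1$, they do so locally faster than any power of $\varepsilon$, and no energy concentrates. These statements are local. We use no boundary regularity theory.

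Let $I(N)>0$ be the least relative perimeter of a subset of half the volume of a connected $N$. For disjoint domains $N_1,N_2\subset N$,
$$\ell_{p+1}(N)\ge\ell_p(N_1)+I(N_2).\tag{2}$$
Indeed, the condition $\int_{N_2}v=0$ lowers the index of $\mathcal A$ by at most one. By the Modica–Mortola inequality it forces energy at least $I(N_2)-o(1)$ in $N_2$. Now restrict to $N_1$.

**Lemma 10.** *Suppose that smooth walls of total area $b$ cut $N$ into finitely many cells. Suppose each closed cell carries a smooth function without critical points whose level sets have area at most $\alpha$. Then $\ell_p(N)\le p\alpha+b$. For small $\varepsilon$ there is also a pointwise nondecreasing path from $-1$ to $1$ with energy less than $\alpha+b+1$.*

*Proof.* Add constants to make the ranges on different cells disjoint, and call the resulting function $\rho$. Let $d$ be the distance to the walls, and let $\psi(s)=\min\{1,(1+\eta)\tanh(s/\sqrt2)\}$. For a real polynomial $q\ne0$ of degree at most $p$, set
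$$v_q=\operatorname{sgn}q(\rho)\ \psi\Big(\frac1\varepsilon\min\Big\{d,\ \frac{\operatorname{dist}(\rho,q^{-1}(0))}{|\nabla\rho|}\Big\}\Big).$$
As in [GG], we include the complex roots. This makes $q\mapsto v_q$ a continuous odd map $S^p\to H^1$.

Where $|v_q|<1$, the minimum has gradient at most $1+O(\varepsilon)$. The function $\Psi=\frac12\psi'^2+W(\psi)$ is nonincreasing and compactly supported on $[0,\infty)$. Hence
$$E_\varepsilon(v_q)\le\frac{1+O(\varepsilon)}{c_0\varepsilon}\int\Big[\Psi\Big(\frac d\varepsilon\Big)+\sum_{q(z)=0}\Psi\Big(\frac{|\rho-\operatorname{Re}z|}{\varepsilon|\nabla\rho|}\Big)\Big].$$
As $\varepsilon\to0$ and then $\eta\to0$, the right side is at most $b+p\alpha+o(1)$, uniformly in $q$. For the path, use $q(\rho)=s-\rho$, and join its ends to $\pm1$ through $\pm\psi(d/\varepsilon+r)$, $r\ge0$. ∎

### Cylindrical extensions

Let $X=X(D)$ be noncompact. Let $a_k$ be the largest area of a component of $\partial D_k$. By Proposition 7(4), $a_k$ decreases **strictly** to a limit $a\ge0$.

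Near $\partial D_k$ write $g=dt^2+\gamma_t$, with $t$ positive outside. Then $\operatorname{tr}\dot\gamma_t<0$ for small $t$. Fix a smooth $\varrho$ with $0\le\varrho'\le1$, equal to the identity on $(-\infty,\frac12]$ and constant on $[1,\infty)$. For small $\tau>0$ define
$$N_{k,\tau}=D_k\cup\big(\partial D_k\times[0,1/\tau]\big),\qquad g_\tau=dt^2+f(t)^2\gamma_{r(t)}\ \text{ for }t\ge0,$$
where $r(t)=\tau\varrho(t/\tau)$ and $f(t)=1-\tau^2(t-r(t))$. This metric is smooth, and every slice has mean curvature vector pointing strictly towards increasing $t$.

It is $(1+O(\tau))$-bi-Lipschitz to the metric with a product cylinder. Hence
$$w_p^k:=\lim_{\tau\to0}\ell_p(N_{k,\tau})=\sup_L\ \ell_p\big(D_k\cup(\partial D_k\times[0,L])\big).$$

For a connected closed $T$ we have $I(T\times[0,L])\to|T|$. Indeed, by the Poincaré inequality on $T$, a half-volume set of bounded perimeter has both a nearly full and a nearly empty slice when $L$ is large. So (2) gives
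$$w_{p+1}^k\ge w_p^k+a_k.\tag{3}$$

Fix $j$ and $\eta>0$, and cut $D_j$ into small cells. On each component of $N_{k,\tau}\setminus D_j$, use the function $u$, joined to the cylinder coordinate in a thin collar of $\partial D_k$. Isolate its critical points in tiny cells of total wall area at most 1. Proposition 7(4) and Lemma 10 give
$$\ell_p(N_{k,\tau})\le p(a_j+\eta)+C(j,\eta)\qquad(k\ge j).\tag{4}$$
They also give nondecreasing paths from $-1$ to $1$ with energy bounded independently of $k$ and $\tau$. For closed $M$, small cells alone give $\ell_p(M)=o(p)$.

**Proposition 11 (confinement).** *Fix $p$, $\Lambda$ and a compact $C_0\subset X$. There is a compact $C\subset X$ with the following property. Let $k$ be large. Let $\tau$ be small, and let $g'$ be close to $g$ and equal to $g$ outside $C_0$, both depending on $k$. Then every $(p,\Lambda)$-interface of $N_{k,\tau}$, formed with $g'$, is supported in $C$.*

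*Proof.* In Steps 1–3 we fix a large $k$ and consider interfaces $V_\tau$ along a sequence $\tau\to0$, $g'\to g$.

*Step 1: no energy at the far end.* By monotonicity, $V_\tau$ vanishes on a slab $\{|t-t_0|\le1\}$, with $t_0\ge2$ bounded independently of $\tau$. Let $Y=\chi(t)f\partial_t$, where $\chi$ rises from 0 to 1 inside the slab. The tensor $\mathsf T=e_\varepsilon g_\tau-\varepsilon\,dv\otimes dv$ is divergence free. The Neumann condition gives
$$\int\langle\mathsf T,\nabla Y\rangle=\int_{\partial N}fe_\varepsilon\ge0.$$
Beyond the slab $\nabla Y=f'g_\tau$ and $f'=-\tau^2$, so the integrand is at most $-(n-1)\tau^2e_\varepsilon$. Letting $\varepsilon\to0$ shows that there is no mass beyond the slab, including on $\partial N$.

Thus $V_\tau$ is supported on closed minimal hypersurfaces. Each of them meets $D$, by (F4) applied to the slices and (P1) applied to $u$.

*Step 2: the limit $V^k$ lies in $D_k$ and minimizes to first order.* Let $\vartheta=|\nabla^\Pi t|$. Test stationarity with smoothings of $t_+\partial_t$. Since $t|\partial_tg_\tau|\le C\tau$, we obtain
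$$\int_{\{t>0\}}\vartheta^2\,dV_\tau\le C\tau.\tag{5}$$
So in $\{t>0\}$ the limit consists of finitely many slices. A component of $V_\tau$ that reaches height $t_1>0$ meets every lower level, because it meets $D$. By Hausdorff convergence there are therefore no such slices, and $\operatorname{spt}V_\tau\subset\{t\le o(1)\}$.

We may now regard $V_\tau$ as lying in $M$. Let $Y$ be a smooth field with $Y^t\le0$ on $\partial D_k$. From $\operatorname{div}_\Pi Y=\frac12\operatorname{tr}_\Pi\mathcal L_Yg$ we get, on the part of the support where $t\ge0$,
$$\operatorname{div}^g_\Pi Y-\operatorname{div}^{g_\tau}_\Pi Y=\tfrac12(1-r')\,Y^t\operatorname{tr}_\Pi\dot\gamma_0+o(1)\ge-C\vartheta^2-o(1).$$
The inequality uses $\operatorname{tr}\dot\gamma_0<0$. By (5), $\delta V^k(Y)\ge0$. In particular $V^k$ has bounded first variation, and so has no atoms.

*Step 3: $V^k$ is integral.* By the index bound, along a subsequence all but at most $p$ points have a neighbourhood in which $V_\tau$ is stable for small $\tau$. Near such a point of $\partial D_k$, test stability with $\zeta t_+$, where $\zeta$ is a cutoff. Since $t_+^2|\operatorname{Ric}_{g_\tau}|\le C$, this bounds $\int\zeta^2t_+^2|A|^2$.

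Now $|g_\tau-g|\le Ct_+$ and $|\nabla(g_\tau-g)|\le C$. So the $g$-mean curvature of $V_\tau$ is at most $C(1+t_+|A|)$, which is locally bounded in $L^2$. Singular sets do not contribute to the first variation, by the area bounds in balls. Allard's compactness theorem and the absence of atoms show that $V^k$ is integral.

*Step 4: $k\to\infty$.* Suppose the proposition fails. Then for each $j$ there are $k>j$ and a sequence as above whose supports leave $D_j$. So $\operatorname{spt}V^k$ contains a continuum joining $D$ to $\partial D_j$. By (F3), the $V^k$ subconverge in $X$ to a stationary varifold $V$ of finite mass, supported on a minimal hypersurface of $X$. For every $j$, its support contains a continuum joining $D$ to $\partial D_j$.

Consider a half-ball of $X$, and extend the outer normal $\nu$ of its face. Let $Y$ be compactly supported there, and let $\zeta\ge0$ be a cutoff equal to 1 on $\operatorname{spt}Y$. By Proposition 7(3), the fields $\pm Y-2\|Y\|_\infty\zeta\nu$ point into $D_k$ for large $k$. So the first variations of the $V^k$ in the half-ball are locally uniformly bounded, and their limit $V^+$ is integral.

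If $Y\cdot\nu\le0$ on the face and $\eta>0$, then $Y-\eta\zeta\nu$ points into $D_k$ for large $k$. So $V^+$ minimizes to first order.

By Lemma 2, $\operatorname{spt}V$ is closed in $M$. By thickness, its components are compact subsets of $X$. Only finitely many meet $D$. This contradicts the existence of the continua. ∎

## 5. Existence of one saddle

**Proposition 12.** *Every $X=X(D)$ contains a saddle.*

*Proof.* Suppose not. Then every closed minimal hypersurface in $X$ has a contracting side and is stable.

Take $\Lambda$ exceeding by 1 the uniform energy bound for the nondecreasing paths. If $X=M$ is closed, let $N=M$. Otherwise let $N=N_{k,\tau}$, chosen so that $\operatorname{int}D_k$ contains the supports of all $(1,\Lambda)$-interfaces and all stable closed minimal hypersurfaces in $X$ of area at most $2\Lambda$.

*Step 1: an ordered chain of solutions.* Fix a small $\varepsilon$. By the Sard–Smale theorem there are arbitrarily small functions $\theta$ for which all Neumann solutions of $-\varepsilon^2\Delta v+W'(v)=\theta$ are nondegenerate. There are then finitely many solutions. Take $|\theta|<\varepsilon^3$ so small that each solution of index at most 1 is within $\varepsilon^3$ in $C^1$ of a critical point of $E_\varepsilon$ of index at most 1.

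For $\lambda>\sup|W''|$, consider the smooth flow on $C^1(N)$ given by
$$\dot v=\mathcal Tv-v,\qquad\mathcal Tv=(\lambda-\varepsilon^2\Delta)^{-1}\big(\lambda v-W'(v)+\theta\big).$$
It is a gradient flow of the forced energy. It preserves order, because $\mathcal T$ does. Every orbit converges, since $\mathcal T$ is compact and large constants are barriers. The stable set of a solution is an immersed submanifold whose codimension is its index.

Smooth our path, make it strictly increasing, and put it in general position. Its points then converge to solutions $z_0\le\dots\le z_m$ of index at most 1, with $z_0\approx-1$ and $z_m\approx1$. The parameters converging to the $z_i$ form consecutive intervals. The common endpoint of two such intervals belongs to one of them. Hence one of $z_i,z_{i+1}$, which we call the *source*, has arbitrarily close functions that flow to the other.

As $\varepsilon\to0$, these chains subconverge, in Hausdorff distance in $L^1$, to a compact nested family $\mathcal C$ of sets (the sets where the limits equal $+1$). It contains $\emptyset$ and $N$. By (F7) and the constancy theorem, each member can be taken open, with relative boundary a finite union of closed minimal hypersurfaces.

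A *gap* is a set $\Omega'\setminus\bar\Omega$, where $\Omega\subsetneq\Omega'$ are consecutive members of $\mathcal C$. These two members are limits of consecutive solutions $z\le z'$. Along a subsequence, let $Z_0$ be the support of the interface of the source.

*Step 2: a component $S$ of $Z_0$ that meets the gap lies in it.* By symmetry, let $z$ be the source. Let $Z'$ be the support of the interface of $z'$. Since $\partial\Omega\subset Z_0$, the component $S$ misses $\bar\Omega$. Outside $\bar\Omega'\cup Z'$ we have $z'\to-1$, and hence $z\to-1$, locally uniformly. So $S\subset\bar\Omega'\cup Z'$.

If $S$ left $\bar\Omega'$, it would share an open piece with $Z'$ and so be a component of $Z'$. It would also meet $\partial\Omega'\subset Z'$ without lying in it, which is impossible. Thus $S\subset\bar\Omega'$, and (F1) gives $S\subset\Omega'$.

*Step 3: every trapping domain $D'$ in the gap meets $Z_0$.* Let $\chi$ be smooth and nondecreasing, equal to $-1$ on $(-\infty,-\frac12]$ and to $1$ on $[\frac12,\infty)$. Put
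$$F(s)=W(s)-\varepsilon^2\chi(s)+\varepsilon^3s,\qquad s_-=-1-\varepsilon^2 .$$
Let $s_+$ be the first zero of $F$ above $s_-$, so that $1-s_+\sim\varepsilon$. The solution of $q'=\sqrt{2F(q)}$ with $q(0)=s_-$ reaches $s_+$ in time $O(|\log\varepsilon|)$. Extend it by constants.

Let $d$ be the signed distance to $\partial D'$, positive inside, and put $\beta=q(d/\varepsilon)$. Near $\partial D'$ we have $\Delta d\ge c>0$. So in the transition layer
$$\varepsilon^2\Delta\beta-W'(\beta)=\varepsilon^3-\varepsilon^2\chi'(q)+\varepsilon q'\Delta d\ge\varepsilon^3.$$
The same bound holds where $\beta$ is constant, and the only kink is convex. Thus $\mathcal T\beta\ge\beta$ and $\mathcal T(-\beta)\le-\beta$. The flow therefore preserves each of the conditions $v\ge\beta$ and $v\le-\beta$.

Suppose $D'$ misses $Z_0$. If the source is $z'$, then $z'>\beta$ by (F7), and hence $z\ge\beta$. If the source is $z$, then likewise $z'\le-\beta$. Both are impossible, since $z\to-1$ and $z'\to1$ in $L^1(D')$.

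*Step 4: contradiction.* Let $\mathcal L$ be the Hausdorff closure of the family of boundary components of members of $\mathcal C$. By (F1) and (C), it is a compact family of pairwise disjoint closed minimal hypersurfaces in $X$.

Suppose $\mathcal L\ne\emptyset$. By Lemma 4(a), some $S\in\mathcal L$ has sides of largest area. Let $\sigma$ be a contracting side of $S$. By (∗), a connected $U_\sigma$ meets no member of $\mathcal L$. So $U_\sigma$ lies in the gap between the largest member of $\mathcal C$ missing it and the smallest member containing it. Let $G_0$ be the component of this gap containing $U_\sigma$. No member of $\mathcal L$ meets a gap, so $S\subset\partial G_0$. If $\mathcal L=\emptyset$, let $G_0=N$, which is then the only gap.

Let $Z$ be the union of the relative boundary of $G_0$ and the components of $Z_0$ lying in $G_0$. By Steps 2 and 3, $G_0\setminus Z$ contains no trapping domain. In particular $Z\ne\emptyset$, since $D\subset N$.

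Among the sides facing $G_0\setminus Z$, the largest area is attained by $\sigma$ or by a hypersurface inside $G_0$. In the second case all sides of that hypersurface attain it, and one of them is contracting. By Proposition 7(4), the components of $N\setminus Z$ and of $X\setminus Z$ correspond through their intersections with $D_k$. So Lemma 8 produces a trapping domain in $G_0\setminus Z$, a contradiction. ∎

## 6. Proof of Theorem A

Suppose that a trapping domain $D_*$, which we may take connected, meets only finitely many saddles. Among connected trapping domains in $X(D_*)$, choose one whose generated region $X_1$ contains the fewest saddles. Call these saddles $\Gamma_1,\dots,\Gamma_m$. By Proposition 12, $m\ge1$. The following hold.

**(a)** *$X_1\setminus\Gamma_i$ contains no trapping domain.* Such a domain would generate a region in $X_1$ missing $\Gamma_i$.

**(b)** *A closed minimal hypersurface $S\subset X_1$ that meets some $\Gamma_i$ is one of $\Gamma_1,\dots,\Gamma_m$.* Otherwise $S$ has a contracting side, and Lemma 8 gives a trapping domain in $X_1\setminus S$. The region it generates misses $S$, so it does not contain $\Gamma_i$.

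**(c)** *All sides of the $\Gamma_i$ are expanding.* This follows from Lemma 9, (a) and finiteness.

By Lemma 6(b), each $\Gamma_i$ has arbitrarily small connected trapping neighbourhoods, formed from disjoint collars of its sides, with boundary area at most $2|\Gamma_i|+2$. Call these *standard*. With (a) this gives:

**(d)** *The $\Gamma_i$ meet pairwise.*

Put $\Gamma=\Gamma_1$ and $\mathcal R=\bigcup_i|\Gamma_i|\,\mathbb Z$. The set $\mathcal R$ is closed and discrete.

Minimal hypersurfaces disjoint from $\Gamma$ might still accumulate at $\Gamma$. As in [S2], we remove them by a conformal perturbation. Here it is localized near one regular point.

**Lemma 13.** *Let $D$ be a sufficiently small standard neighbourhood of $\Gamma$, and let $X=X(D)$. There is a compact $C_0\subset X$ with the following property. For every standard $D'\subset D$ there is a smooth $\phi$ supported in $C_0$ such that, for small $s>0$, every closed minimal hypersurface of $(X,g_s)$, $g_s=e^{2s\phi}g$, meets $D'$.*

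*Proof.* Take a small Fermi box $\{|x|,|y|<\rho\}$ about a regular point of $\Gamma$, in which $\Gamma=\{y=0\}$. Put $\xi=|x|^2+|y|$. Let $\beta$ be smooth, with $\beta'<0$ on $[0,\rho^2/2)$ and $\beta=0$ afterwards. Put $\Lambda_0=2|\Gamma|+3$.

By Lemma 4(b), $\Gamma$ has a neighbourhood $U$ with the following property. Let $S\subset U\setminus\Gamma$ be a stable closed minimal hypersurface for a metric near $g$, of area at most $\Lambda_0$. Then $S$ is the front of a collar $K$ of a side $\sigma$ of $\Gamma$. It meets the box in one smooth graph, which passes through $\{\xi<\rho^2/2\}$ and along which $\nabla\xi$ points strictly out of $K$.

By (C), we may take $D\subset U\cap X_1$ so small that every stable closed minimal hypersurface of area at most $\Lambda_0$ that meets $D$ and misses $\Gamma$ lies in $U$. All these hypersurfaces lie in a compact subset of $X$. Let $\chi$ be a cutoff equal to 1 near this subset and near $D$, with compact support $C_0\subset X$. Let $\phi$ be $\chi\,\beta(\xi)$, smoothed inside $\operatorname{int}D'$.

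Suppose that, for some sequence $s\to0$, a closed $g_s$-minimal hypersurface in $X$ misses $D'$. Then the region generated by $D'$ for $g_s$ is a proper subset of $X$. By Proposition 7 and (F1), its boundary has a stable component $S_s\subset X$ of area at most $\Lambda_0$. By (P1) applied to $u$, the hypersurface $S_s$ meets $D$. By (C), for small $s$ it is closed and lies in $U$ and in the interior of $\{\chi=1\}$. So it is the front of a collar $K$ as above.

The $g$-mean curvature vector of $S_s$ is $ns(\nabla\phi)^\perp$. It points weakly into $K$, is nonzero somewhere, and vanishes near the singular set. So the side of $S_s$ facing $K$ is expanding for $g$. The extended Lemma 6(b) gives a thin collar $K'\subset K$ of this side, whose smooth front has mean curvature vector pointing out of $K'$.

Let $G$ be the component of $X\setminus\Gamma$ faced by $\sigma$. It contains $S_s$. By Proposition 7(4) with $k=0$, no other side of $\Gamma$ faces $G$. So for large $k$, the set $(D_k\cap G)\setminus(K\setminus\overline{K'})$ is a trapping domain missing $\Gamma$. This contradicts (a). ∎

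We now find numbers $a\ge0$ and $w_p$ such that
$$w_p\in\mathcal R,\qquad w_{p+1}>w_p+a,\qquad\limsup_{p\to\infty}w_p/p\le a.\tag{6}$$

**Case 1: $X(D)$ is noncompact for all small standard $D$.** Fix $D$ as in Lemma 13, and fix $p$. Apply Proposition 11 with a mass bound given by (4). Take $k$ large and $\tau$ small.

For small $s$, the width $\ell_p(N_{k,\tau},g_s)$ is the mass of an interface supported in $C$, all of whose components meet $D'$. Let $s\to0$, then shrink $D'$ to $\Gamma$, and use (F3). Then $\ell_p(N_{k,\tau})$ is the mass of a stationary integral varifold supported on disjoint closed minimal hypersurfaces in $C$, each meeting $\Gamma$.

By (b) and (d), this varifold is a multiple of one $\Gamma_i$. So $w_p^k\in\mathcal R$ for large $k$. By (4) and a diagonal argument, there is a subsequence along which each $w_p^k$ is eventually a constant $w_p$. Then (3), for a large $k$, gives
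$$w_{p+1}\ge w_p+a_k>w_p+a.$$
The last condition in (6) follows from (4).

**Case 2: $X(D)=M$ is closed for arbitrarily small $D$.** Then every closed minimal hypersurface meets $\Gamma$, and so is one of the $\Gamma_i$. Put $a=0$ and $w_p=\ell_p(M)$. By (F6), (d) and Lemma 10, only strict monotonicity remains to be shown. We use a perturbation from [S2, §6].

Let $\phi\ge0$ be supported away from the $\Gamma_i$ and equal to 1 on a ball $B$. By (F3), for small $s$ the interface realizing $\ell_{p+1}(M,e^{2s\phi}g)$ misses $\operatorname{spt}\phi$. So this width lies in $\mathcal R$, and by continuity it equals $w_{p+1}$.

The perturbed energy exceeds the original one by at least $s$ times the energy in $B$. The proof of (2) therefore gives $w_{p+1}\ge w_p+sI(B)>w_p$.

**Conclusion.** Put $e_p=w_p-pa$. By (6), $e_p$ is strictly increasing and $\limsup e_p/p\le0$. Two of $w_p,\dots,w_{p+m}$ are multiples of the same $|\Gamma_i|$. The difference of the corresponding terms of $(e_p)$ is a positive element of the closed discrete set
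$$\{\,l|\Gamma_i|-ja:\ l\in\mathbb Z,\ 1\le i,j\le m\,\}.$$
This set has a least positive element $\eta$. So $e_{p+m}\ge e_p+\eta$ for every $p$, contradicting $\limsup e_p/p\le0$. This proves Theorem A. Corollary B is the case where the trapping domain is $M$. ∎

## 7. Proof of Theorem C

Suppose there is a saddle. If all its sides are expanding, Lemma 6(b) gives a trapping domain. If one side is neutral, Lemma 9 gives a trapping domain or infinitely many saddles. By Theorem A, there are infinitely many saddles in every case.

Now suppose there is no saddle. Part 1 follows from Theorem A and the definitions.

For part 2, take $h\ge0$ vanishing on $B$ and large outside a larger compact domain. Put $\mathcal J(A)=P(A)+\int_Ah$. Call a bounded set $A$ a *hull* if $\mathcal J(A)\le\mathcal J(A')$ for all bounded $A'\supset A$. Equivalently, $\mathcal J(A\cap F)\le\mathcal J(F)$ for all bounded $F$. The second form shows that the hulls contained in a fixed hull form a compact family in $L^1$. A minimizer of $\mathcal J$ among sets containing $B$ is a hull.

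We claim that, for every $\delta>0$, a hull $A$ of positive volume contains a hull $A'$ with $0<\operatorname{Vol}(A\setminus A')\le\delta$. Suppose not. Let $F\subset A$ satisfy $0<\operatorname{Vol}(A\setminus F)\le\delta$. Every minimizer of $\mathcal J$ between $F$ and $A$ is a hull, and so equals $A$. Hence $\mathcal J(F)>\mathcal J(A)$.

With the hull property, this shows that $A$ minimizes $\mathcal J$ among sets within volume $\delta$ of it, strictly among its subsets. Lemma 5, applied in a thin neighbourhood of $\partial A$, then gives a trapping domain. This contradicts part 1 and proves the claim.

Start from a hull containing $B$. Repeatedly pass to a subhull of least volume among those that lose volume at most $\delta$. Two consecutive steps lose more than $\delta$, so we reach $\emptyset$ in finitely many steps. As $\delta\to0$, these chains subconverge to a nested family of hulls $A_v$ with $\operatorname{Vol}A_v=v$. Since $h=0$ on $B$, they satisfy part 2. ∎
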